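\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\tilde}[1]{\widetilde{#1}}
\DeclareMathOperator{\Pic}{Pic}
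\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Subvarieties of very general abelian varieties]{Euler characteristics of subvarieties of very general abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every positive-dimensional subvariety of codimension at least two in a very general abelian variety of dimension \(g\) has holomorphic Euler characteristic at least \(2^{(g-2)/200}\). Exponential growth is optimal in every fixed codimension. The proof tropicalizes the abelian variety one circle at a time.
\end{abstract}

\maketitle

\section{Introduction}

Tropical geometry is commonly used to count subvarieties. Halle and Rose \cite{HR} use it to count genus \(g\) curves on abelian varieties of dimension \(g=2,3\), and they recover the lattice counts of \cite{Go,LS}. These counts exist because, in such dimensions, a general abelian variety is isogenous to a Jacobian. For \(g\ge4\) this fails, and even the reduced Gromov--Witten invariants of non-degenerate classes vanish \cite{BOPY}. A question therefore comes before any count: how simple can a subvariety of a general abelian variety be?

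For a projective variety \(X\), put \(\chi(X)=\chi(\tilde X,\omega_{\tilde X})\), where \(\tilde X\) is any resolution. For a curve this is the geometric genus minus one. A proper subvariety of a simple abelian variety has \(\chi\ge1\) by \cite{GL1,EL}, and theta divisors attain this value in every dimension. In higher codimension the basic estimate is the generalized Castelnuovo--de Franchis inequality.

\begin{thm*}[Pareschi--Popa \cite{PP}]
Let \(V\) be an irregular smooth projective variety with no fibration onto a variety of maximal Albanese dimension and of smaller positive dimension. Then \(\chi(V)\ge h^{1,0}(V)-\dim V\).
\end{thm*}

No such inequality can be more than linear, since the loci \(W_1\) and \(W_{g-2}\) in a Jacobian both have \(\chi=g-1\). We show that a very general abelian variety behaves quite differently. Apart from points and divisors, all of its subvarieties are exponentially complicated.

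\begin{thm}\label{thm_main}
Let \(A\) be a very general complex abelian variety of dimension \(g\ge3\), with a polarization of any type. Every subvariety \(X\subset A\) with \(1\le\dim X\le g-2\) satisfies
\[
\chi(X)\ge 2^{(g-2)/200},
\]
and some such subvariety satisfies \(\chi(X)\le 2^g-2\).
\end{thm}

There is no hypothesis on the degree or the singularities of \(X\). The central case is codimension two, where the right-hand side of the inequality of Pareschi and Popa can be as small as \(2\).

\begin{thm}\label{thm_codim2}
If \(X\subset A\) as above has codimension two, then \(\chi(X)\ge 2^{(g-2)/190}\).
\end{thm}

In terms of irregular varieties, we obtain a logarithmic form of the Castelnuovo--de Franchis inequality.

\begin{cor}\label{cor_cdf}
Let \(V\) be a smooth projective variety whose Albanese variety is very general of dimension \(g\), and whose Albanese image has dimension \(d\le g-2\). Then \(h^{d,0}(V)\ge 2^{(g-2)/200}\). If \(d=\dim V\), then
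\[
g\le 2+200\log_2\chi(V).
\]
\end{cor}

The closest earlier results on very general abelian varieties are the following. Pirola \cite{Pi} proved that for \(g\ge4\) every curve has geometric genus greater than \(g(g-1)/2\); Alvarado \cite{Al} mentions the possibility of an exponential improvement. Engel and Schreieder \cite{ES} bound the \emph{degrees} of subvarieties from below, exponentially so for curves. This does not bound \(\chi\), since isogenies raise the degree of a subvariety without raising \(\chi\).

Halle and Rose degenerate an abelian variety to a real torus in one step. We degenerate it to a circle, keep the abelian part \(B\) of dimension \(g-1\), and repeat. A subvariety becomes a kind of graph over the circle, whose vertices and edges are subvarieties of \(B\). Each degeneration also produces a new generic point of \(B\), and we are free to choose where this point lands on all later circles. In codimension two we follow divisors containing two translates of a subvariety. A Lefschetz theorem keeps these divisors irreducible from one step to the next, while our choices force their Euler characteristics to halve again and again.

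\subsection{Acknowledgements}

Several ingredients come from earlier work. Rank one degenerations and their extension classes were used to study curves on Jacobians in \cite{BP,Ma}. Proposition \ref{prop_ineq} rests on generic vanishing for Hodge modules \cite{PS}. The connectedness step in Proposition \ref{prop_lef} is an analogue of Simpson's Lefschetz theorem for the leaves of a one-form \cite{Si}. For related tropical statements on connectedness and on Euler characteristics, see \cite{CP,HSWW}.

\section{Definitions}

\subsection{Notation}

Subvarieties are closed and irreducible, and a divisor is a subvariety of codimension one. A point has \(\chi=1\). If \(\pi\) is an isogeny and \(W\) is a subvariety of its target, then
\begin{equation}\label{eq_cover}
\sum_{W'}\chi(W')=\deg\pi\cdot\chi(W),
\end{equation}
where \(W'\) runs over the components of \(\pi^{-1}(W)\). In a simple abelian variety, a proper subvariety has finite stabilizer, and the positive multiples of a non-torsion point are Zariski dense.

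\begin{defn}
A subvariety \(X\subset A\) is \emph{primitive} if its preimage under every isogeny \(A'\to A\) is irreducible.
\end{defn}

Over \(\CC\) this means that \(\pi_1(\tilde X)\to\pi_1(A)\) is surjective. If \(A\) is simple and \(\dim X>0\), then the image has finite index. Hence \(X\) is the birational image of a primitive subvariety under an isogeny.

\begin{defn}
Let \(A\) be an abelian variety of dimension \(g\) over an algebraically closed field of characteristic zero, with points \(a_1,\dots,a_r\). The tuple \((A;a_1,\dots,a_r)\) is \emph{generic} if it cannot be defined over an algebraically closed subfield of transcendence degree less than \(g(g+1)/2+rg\) over \(\QQ\). For \(\lambda\in\ZZ^r\) we write \(a(\lambda)=\sum\lambda_ia_i\).
\end{defn}

Equivalently, after choosing a polarization, the tuple lies over the generic point of the moduli space of \(r\)-pointed polarized abelian varieties of that type. This space is an irreducible variety over \(\QQ\). Very general complex tuples are generic. Genericity is unaffected by isogenies and by replacing the \(a_i\) with non-zero multiples. It implies that \(A\) is simple and that \(a(\lambda)\) is non-torsion for \(\lambda\ne0\). We prove our theorems for every generic \(A\).

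\subsection{Degenerations to a Circle}

Let \(g\ge2\), let \(\delta=\operatorname{diag}(d_1,\dots,d_g)\) be a polarization type, and let \(\tau\) be a period matrix. The group
\[
G=\CC^g/(\delta\ZZ^g+\ZZ\tau e_1+\dots+\ZZ\tau e_{g-1})
\]
does not depend on \(\tau_{gg}\). It is an extension \(1\to\CC^\times\to G\xrightarrow{p}B\to0\), where \(B\) is an abelian variety of dimension \(g-1\). Thus \(G\) is the complement of the zero section in some \(\cL\in\Pic^0(B)\). Let \(z\) be the tautological section of \(p^*\cL\).

The image of \(\tau e_g\) in \(G\) is \(s\cdot u\), where \(s=\exp(2\pi i\tau_{gg}/d_g)\) and \(u\) does not depend on \(\tau_{gg}\). Put \(b=p(u)\). For small \(s\ne0\), the quotient \(A_s=G/(su)^{\ZZ}\) is an abelian variety of type \(\delta\). We take the other entries of \(\tau\) to be very general. Then \(B\) is simple, \(b\) and \(\cL\) are non-torsion, and \(A_s\) is simple for very general \(s\).

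Write \(s=t^N\). Mumford's construction \cite{Mu} extends the constant family \(G\) over the punctured \(t\)-disc to a smooth space \(\tilde\cP_N\) over the disc, on which \(p\) is still defined. Its central fibre is a chain of \(\PP^1\)-bundles \(P_j\to B\), indexed by \(j\in\frac1N\ZZ\), and consecutive members meet along a section. The component \(P_j\) contains the limits of the points \(s^j\gamma\) with \(\gamma\in G\). The quotient \(\cP_N=\tilde\cP_N/(su)^\ZZ\) is projective over the disc.

We obtain an abelian variety \(A_\KK\) over the field \(\KK\) of convergent Puiseux series in \(s\). Every point of \(A_\KK(\KK)\) has a lift of the form \(s^x\gamma(t)\), with \(x\in\QQ\) and \(\gamma\) a germ of a holomorphic map to \(G\). We call \(x\) the \emph{height} of the lift and \(p(\gamma(0))\in B\) its \emph{reduction}. Changing the lift changes this pair by a multiple of \((1,b)\). So the height is the tropicalization map to the circle \(\RR/\ZZ\).

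\begin{lem}\label{lem_degen}
Let \((A;a_1,\dots,a_r)\) be a generic complex tuple with \(g\ge2\), and let \(q\in\QQ^r\). There are a degeneration as above and a field isomorphism \(\CC\cong\KK\) identifying \(A\) with \(A_\KK\), such that \(a_i\) has a lift of height \(q_i\) and reduction \(\bar a_i\), and \((B;\bar a_1,\dots,\bar a_r,b)\) is generic.
\end{lem}

\begin{proof}
Let \(\delta\) be the type of a polarization on \(A\), and take the points \(s^{q_i}\gamma_i\) with \(\gamma_i\in G\) very general. The resulting tuple on \(B\) is very general. So is the tuple on \(A_s\) for very general \(t\), and hence the tuple over \(\KK\) is generic. That tuple and the given one define embeddings of the same finitely generated field into \(\KK\) and into \(\CC\). Both are algebraically closed fields of the cardinality of the continuum, so some isomorphism \(\CC\cong\KK\) matches the two embeddings.
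\end{proof}

Field isomorphisms preserve \(\chi\), primitivity and inclusions. When we apply the lemma, we say that we \emph{degenerate with heights \(q\)}, and we write \(q(\lambda)=\sum\lambda_iq_i\).

\subsection{Slices, Vertices and Edges}\label{sec_slices}

Let \(X\subset A_\KK\) be a subvariety of dimension \(d\), with \(1\le d\le g-1\).

\begin{defn}
For \(x\in\QQ\), the \emph{slice} \(X(x)\subset B\) is the Zariski closure of the set of reductions of height \(x\) lifts of points of \(X(\KK)\).

A \emph{vertex} of \(X\) is a pair \((D,x)\), where \(D\) is a \(d\)-dimensional component of \(X(x)\). An \emph{edge} of \(X\) is a pair \((Y,J)\), where \(Y\subset B\) has dimension \(d-1\), and \(J\) is a maximal open interval such that \(Y\) is a component of \(X(x)\) for all rational \(x\in J\) outside a discrete set.
\end{defn}

Slices preserve inclusions. In the situation of Lemma \ref{lem_degen}, for \(\lambda\in\ZZ^r\) and \(\mu\in\ZZ\) we have
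\begin{equation}\label{eq_shift}
\big(X+a(\lambda)\big)\big(x+q(\lambda)+\mu\big)=X(x)+\bar a(\lambda)+\mu b .
\end{equation}
In particular \(\ZZ\) acts on vertices and on edges. We call two of them \emph{equivalent} if they lie in the same orbit.

To compute slices we use semistable reduction \cite{KKMS}. For suitable \(N\) it gives a smooth space \(\cX\), projective over the \(t\)-disc, with reduced simple normal crossing central fibre. It comes with a map to \(\cP_1\) which resolves the fibres of \(X\) over \(t\ne0\). Let \(\tilde\cX\) be the pullback of the cover \(\tilde\cP_1\to\cP_1\), and let \(X_v\) be the components of its central fibre. They are smooth projective varieties mapping to \(B\) by \(p\). Define \(h(v)\in\frac1N\ZZ\) by \(\operatorname{div}(z)=N\sum h(v)X_v\). Restricting \(z/s^{h(v)}\) to \(X_v\) gives
\begin{equation}\label{eq_balance}
p^*\cL|_{X_v}\cong\cO_{X_v}\Big(N\sum_{w\ne v}\big(h(w)-h(v)\big)\,X_w\cap X_v\Big).
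\end{equation}

Call \(x\in\QQ\) \emph{regular} if \(x\notin\frac1N\ZZ\). Write \(X_{>x}\) for the union of the \(X_v\) with \(h(v)>x\), and similarly for the other inequalities. For regular \(x\) put \(S_x=X_{<x}\cap X_{>x}\). This is a finite union of smooth projective varieties of dimension \(d-1\). The letter \(\eps\) denotes a sufficiently small positive rational number.

\begin{lem}\label{lem_slices}
\leavevmode
\begin{enumerate}
\item For regular \(x\), the slice \(X(x)=p(S_x)\) is non-empty of pure dimension \(d-1\). It is constant on each component of \(\RR\setminus\frac1N\ZZ\).
\item There are finitely many vertices and edges up to equivalence. A given subvariety of \(B\) fails to lie in \(X(x)\) for some arbitrarily large and some arbitrarily negative regular \(x\). In particular, edges are bounded.
\item If \(x\) is an endpoint of an edge \((Y,J)\), then \(Y\subset D\) for some vertex \((D,x)\). Every component of \(X(x)\) which is not a vertex is a component of both \(X(x-\eps)\) and \(X(x+\eps)\).
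\item If \((D,x)\) is a vertex, then \(D=p(X_v)\) for some \(v\) with \(h(v)=x\). Moreover, \(X_v\) contains components \(Z_\pm\) of \(S_{x\pm\eps}\) whose images in \(B\) are distinct and have dimension \(d-1\).
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that a point of \(\tilde\cX\) lies on exactly the components \(X_{v_0},\dots,X_{v_m}\). The heights of the arcs through it are the convex combinations of the \(h(v_i)\) with positive rational coefficients. Hence
\[
X(x)=p(X_{\le x}\cap X_{\ge x})
\]
for every \(x\). This gives the formula and the constancy in (1), the finiteness in (2), and the first claim in (4).

Let \(\bar X\subset\tilde\cP_N\) be the closure of the preimage of \(X\). Every point of its central fibre is the limit of an arc outside that fibre. So \(X(j)\) is the closure of the image of the part of \(\bar X\cap P_j\) away from the two sections, and \(\bar X\) meets these sections in \(X(j\pm\eps)\). Now \(\bar X\cap P_j\) has pure dimension \(d\), the sections are Cartier divisors in \(P_j\), and \(\dim X(j\pm\eps)\le d-1\). It follows that \(X(j\pm\eps)\) has pure dimension \(d-1\) and that \(X(j)=p(\bar X\cap P_j)\). Each component of \(\bar X\cap P_j\) either maps onto a vertex or is the full \(\PP^1\)-bundle over its image. This proves (3).

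For (4), write the divisor in \eqref{eq_balance} as \(\Delta_+-\Delta_-\), according to the sign of \(h(w)-h(v)\). The cycle \(p_*\Delta_+-p_*\Delta_-\) is rationally equivalent to \(c_1(\cL)\cdot p_*[X_v]\). So the two effective cycles \(p_*\Delta_\pm\) have the same degree. Suppose that they are equal. Cutting with hyperplanes gives a curve \(C\subset B\) such that \(c_1(\cL)\cdot C\) is torsion in \(CH_0(B)\). Since \(C\) generates \(B\), the composite \(\Pic^0(B)\to J(\tilde C)\to B\) is an isogeny. Thus \(\cL\) is torsion, a contradiction. So \(p_*\Delta_+\) and \(p_*\Delta_-\) are non-zero and are not multiples of one and the same subvariety. This proves (4).

Some slice is non-empty, so all are by (3) and (4). Finally, suppose that \(x\) is regular and \(W\subset X(x+\mu)\) for all large integers \(\mu\). Then \(X(x)\) contains \(W-\mu b\) for all such \(\mu\), which forces \(X(x)=B\). This is impossible, and the same argument applies to negative \(\mu\).
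\end{proof}

\subsection{Hodge Modules}\label{sec_hodge}

We use Saito's theory \cite{Sa1} to sort Euler characteristics by support, with the conventions of \cite{FFS}. For a reduced quasi-projective scheme \(p\colon U\to B\), let \(\mathbb D_U\) be its dualizing complex of mixed Hodge modules, and put
\[
\cH_i(U)=H^{-i}p_*\mathbb D_U .
\]
This is Borel--Moore homology relative to \(B\). A closed subset \(Z\subset U\) gives an exact sequence
\[
\cdots\to\cH_{i+1}(U\setminus Z)\to\cH_i(Z)\to\cH_i(U)\to\cH_i(U\setminus Z)\to\cdots .
\]
All these objects lie in the abelian category \(\cC\) of mixed Hodge modules on \(B\) whose underlying right \(\mathcal D\)-module has \(F_{-1}=0\). On \(\cC\), the functor \(F_0\) to coherent sheaves is exact. We use three results.

\begin{itemize}
\item[(H1)] If \((T,\partial)\) is a projective simple normal crossing pair of dimension \(d\), then \(F_0\cH_{d-i}(T\setminus\partial)=R^ip_*\omega_T(\partial)\). The sheaf \(\omega_T(\partial)\) has a filtration whose graded pieces are the canonical sheaves of the strata of the pair. See \cite[Theorem 1 and (1.1.3)]{FFS}.
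\item[(H2)] For \(\cM\in\cC\), the sheaf \(F_0\cM\) satisfies generic vanishing, and so \(\chi(F_0\cM)\ge0\). See \cite{PS}.
\item[(H3)] Let \(W\subset B\) have dimension \(m\), and let \(I_W\) be its intersection Hodge module, Tate twisted by \(m\). Then \(F_0I_W\) is the direct image of \(\omega_{\tilde W}\). If \(Z\) is smooth projective and generically finite onto \(W\), then \(\cH_m(Z)\) is semisimple and contains \(I_W\). See \cite{Sa1,Sa2}.
\end{itemize}

For \(\cM\in\cC\) and a subvariety \(W\subset B\), define
\[
\chi_W(\cM)=\sum_{\supp\cN=W}[\cM:\cN]\;\chi(F_0\cN)\ \ge 0 .
\]
Here \(\cN\) runs over simple objects, and \([\cM:\cN]\) is the multiplicity as a composition factor. These multiplicities can be computed over any open subset of \(B\) which meets \(W\).

For \(Z\) as in (H3), the sheaf \(p_*\omega_Z\) is torsion-free on \(W\), and the higher direct images of \(\omega_Z\) vanish. Therefore
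\begin{equation}\label{eq_mono}
\chi(W)\le\chi_W(\cH_m(Z))=\chi(Z).
\end{equation}
Suppose that \(\dim U=m\) and that some component of \(U\) is an open subset of \(Z\). Over a neighbourhood of the generic point of \(W\), the variety \(Z\) is open and closed in \(U\). Hence
\begin{equation}\label{eq_component}
\chi(Z)\le\chi_W(\cH_m(U)).
\end{equation}

We write \(\Gr_0\) for the graded piece of weight zero.

\begin{lem}\label{lem_weight}
Let \(\cN\in\cC\) be simple with support \(W\). Then \(\Gr_0H^j(B,\cN)\) is one-dimensional if \(\cN=I_W\) and \(j=\dim W\), and is zero otherwise.
\end{lem}

\begin{proof}
Let \(m=\dim W\), and let \(\mathbb V\) be the variation of Hodge structure which \(\cN\) extends. Since \(F_{-1}\cN=0\), its Hodge types \((i,i')\) satisfy \(i\le-m\), and by symmetry \(i'\le -m\). So \(H^j(B,\cN)\) is pure of weight at most \(j-m\). It vanishes for \(j>m\), so weight zero requires that \(j=m\) and that \(\mathbb V\) has type \((-m,-m)\). Finally, \(H^m(B,\cN)\) is a twist of the coinvariants of \(\mathbb V\). As \(\mathbb V\) is simple, these are non-zero only for \(\mathbb V=\QQ(m)\).
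\end{proof}

\section{Proof of main theorem}

The proof has three parts. We first establish two general properties of slices. We then treat curves, and after that codimension two. The remaining dimensions follow from these two cases.

\subsection{Euler Characteristics of Slices}

We keep the notation of Section \ref{sec_slices}.

\begin{prop}\label{prop_ineq}
\leavevmode
\begin{enumerate}
\item Summing over vertices and edges up to equivalence, we have
\[
\chi(X)\ge\sum_{(D,x)}\chi(D)+\sum_{(Y,J)}\chi(Y).
\]
\item If \(y\) is regular and \(Z\) is a component of \(S_y\) with \(\dim p(Z)=d-1\), then \(\chi(Z)\le\chi(X)\).
\item If \(y\) is regular and \(I_W\) is a composition factor of \(\cH_{d-1}(S_y)\), then \(\chi(W)\le\chi(X)\).
\end{enumerate}
\end{prop}

\begin{prop}\label{prop_lef}
Let \(X\) be primitive of dimension \(d\ge2\). Assume that \(\chi(X)<\chi(W)\) for every subvariety \(W\subset B\) of dimension \(d-2\). Then every regular slice of \(X\) is irreducible and primitive.
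\end{prop}

\begin{rmk}\label{rmk_positive}
By Lemma \ref{lem_slices} there is always at least one edge and one vertex. Passing to an edge \(d\) times, we recover the fact that a proper subvariety of a generic abelian variety has \(\chi\ge1\).
\end{rmk}

Both propositions depend on a vanishing statement. For regular \(x<y\), let \(T\) be the union of the \(X_v\) with \(x<h(v)<y\), and put
\[
\partial_+=T\cap X_{>y},\qquad\partial_-=T\cap X_{<x},\qquad U_{x,y}=T\setminus\partial_+=X_{>x}\setminus X_{>y}.
\]

\begin{lem}\label{lem_vanish}
We have \(R^ip_*\omega_T(\partial_\pm)=0\) for \(i>0\). Consequently \(F_0\cH_i(T\setminus\partial_\pm)=0\) for \(i\ne d\).
\end{lem}

\begin{proof}
By symmetry we treat \(\partial_+\). Let \(m\) be a large integer, and let \(\mathcal V\subset\tilde\cP_1\) be the complement of the \(P_j\) with \(|j|>m\). Let \(\mathcal U\subset\tilde\cX\) be its preimage. Then \(\mathcal U\) contains \(T\) and meets finitely many \(X_v\).

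The triple \((s^mz,\,s^m/z,\,s)\) maps \(\mathcal V\) properly to the product of the total space of \(\cL\oplus\cL^{-1}\) with the disc. Indeed, fibrewise over \(B\) this is the toric resolution of \(z_+z_-=s^{2m}\). Let \(\rho\) be the induced map on \(\mathcal U\). It is proper and generically finite onto its image. On \(T\) it is \(p\) followed by the zero section.

The \(\QQ\)-divisor \(\eps\sum(h(v)-x)X_v\) is numerically trivial relative to \(\rho\), and so it is relatively nef and big. Its round-up on \(\mathcal U\) is \(X_{>x}\). Relative Kawamata--Viehweg vanishing, in the analytic form of \cite{Na}, gives \(R^i\rho_*\omega_{\mathcal U}(X_{>x})=0\) for \(i>0\). The same holds with \(y\) in place of \(x\). The first claim now follows from the exact sequence
\[
0\to\omega_{\mathcal U}(X_{>y})\to\omega_{\mathcal U}(X_{>x})\to\omega_T(\partial_+)\to0,
\]
and the second from (H1).
\end{proof}

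\begin{lem}\label{lem_boundary}
Let \(x<y\) be regular and let \(W\not\subset X(x)\). Then
\[
\chi_W(\cH_{d-1}(S_y))\le\chi_W(\cH_d(U_{x,y})).
\]
Moreover, \(F_0\cH_i(S_y)=0\) for \(i<d-1\).
\end{lem}

\begin{proof}
Over \(B\setminus X(x)\) the set \(S_x\) is empty, so that \(\partial_-=\emptyset\) and \(\partial_+=S_y\). Over this open set we therefore have exact sequences
\[
\cH_{i+1}(T\setminus\partial_+)\to\cH_i(S_y)\to\cH_i(T\setminus\partial_-).
\]
Let \(\cN\) be simple with support \(W\) and \(F_0\cN\ne0\). By Lemma \ref{lem_vanish} it does not occur on the right for \(i\le d-1\), nor on the left for \(i<d-1\). This gives the inequality. It also gives the vanishing, since by Lemma \ref{lem_slices}(2) a suitable \(x\) exists for every \(W\).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_ineq}]
For an interval \(I=(x,y)\) with regular endpoints, put \(\chi_W(I)=\chi_W(\cH_d(U_{x,y}))\ge0\). If \(x<y<y'\), then \(U_{y,y'}\) is closed in \(U_{x,y'}\) with complement \(U_{x,y}\). So Lemma \ref{lem_vanish} shows that \(\chi_W(I)\) is additive under subdivision of \(I\). Also \(\chi_{W+b}(I+1)=\chi_W(I)\).

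By flatness and (H1), \(\chi(X)\) is the sum of \(\chi\) over the strata of the central fibre of \(\cX\). Each such stratum has exactly one lift to \(\tilde\cX\) for which the smallest height of a component containing it lies in \((x,x+1)\). These lifts are the strata of the pair \((T,\partial_+)\) for \(y=x+1\). By (H1) and Lemma \ref{lem_vanish},
\[
\chi(X)=\sum_W\chi_W\big((x,x+1)\big).
\]
Cutting intervals at the points of \(x+\ZZ\) and translating the pieces, we deduce that
\begin{equation}\label{eq_orbits}
\sum_i\chi_{W_i}(I_i)\le\chi(X)
\end{equation}
whenever the sets \(\{W_i+\mu b\}\times(I_i+\mu)\), for all \(i\) and all \(\mu\in\ZZ\), are pairwise disjoint.

Let \(I=(x-\eps,x+\eps)\). For a vertex \((D,x)\), we have \(\chi_D(I)\ge\chi(D)\) by \eqref{eq_mono} and \eqref{eq_component}. For an edge \((Y,J)\) with left endpoint \(x\), we have \(Y\not\subset X(x-\eps)\), while \(Y\) is the image of a component of \(S_{x+\eps}\). The same inequalities and Lemma \ref{lem_boundary} give \(\chi_Y(I)\ge\chi(Y)\). Inequivalent vertices and edges satisfy the disjointness condition, so \eqref{eq_orbits} proves (1).

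For any \(W\ne B\), choose a regular \(x<y\) with \(W\not\subset X(x)\). The translates \(W+\mu b\) are distinct. So Lemma \ref{lem_boundary} and \eqref{eq_orbits} give \(\chi_W(\cH_{d-1}(S_y))\le\chi(X)\). This proves (3), and with \eqref{eq_component} it proves (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_lef}]
Fix a regular \(y\). We first show that \(S_y\) is connected. Let \(\tilde\Sigma\) be the dual complex of the central fibre of \(\tilde\cX\), and extend \(h\) to it linearly. The map \(\pi_1(\cX_t)\to\pi_1(\tilde\Sigma/\ZZ)\) is surjective. As \(X\) is primitive, so is the further map to the deck group \(\ZZ\). Thus \(\tilde\Sigma\) is connected.

Intersect \eqref{eq_balance} with the \((d-1)\)-th power of an ample class on \(X_v\). This shows that \(h(v)\) is an average, with positive weights, of the heights of the neighbours of \(v\). Let \(\tilde R\) be the graph obtained by collapsing each connected component of each level set of \(h\) to a point. From every point of \(\tilde R\) one can move upward. Otherwise the corresponding component of a level set would be a subcomplex with no higher neighbour, and hence with no lower neighbour. It would then be all of \(\tilde\Sigma\), which is absurd. Likewise one can always move downward.

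Let \(R=\tilde R/\ZZ\), so that \(\pi_1(\cX_t)\to\pi_1(R)\) is surjective. Suppose that \(b_1(R)\ge2\). Then \(H^1(R,\xi)\ne0\), and so \(H^1(\cX_t,\xi)\ne0\), for every unitary character \(\xi\) of the deck group. By the Hodge decomposition, infinitely many \(P\in\Pic^0(A_s)\) satisfy \(H^1(\cX_t,P)\ne0\). But \(\cX_t\to A_s\) is generically finite and \(d\ge2\). So these \(P\) form a finite union of translates of proper subtori \cite{GL2,Ha}, which is a finite set when \(A_s\) is simple. This contradiction shows that \(b_1(R)\le1\). Since one can always move both upward and downward, \(R\) is a circle and \(\tilde R\to\RR\) is a homeomorphism. Hence \(h^{-1}(y)\) is connected, and so is \(S_y\).

Next put \(\cM=\cH_{d-1}(S_y)\), and consider the spectral sequence
\[
H^j(B,\cH_i(S_y))\Rightarrow H_{i-j}(S_y).
\]
The differentials leaving \(H^{d-1}(B,\cM)\) vanish, because all supports have dimension at most \(d-1\). Those entering it come from terms with \(i<d-1\). These terms have no weight zero part, by Lemmas \ref{lem_weight} and \ref{lem_boundary}. Hence
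\[
\dim\Gr_0H^{d-1}(B,\cM)\le\dim H_0(S_y)=1 .
\]
Suppose that \(\cM\) has no factor \(I_W\) with \(\dim W=d-2\). By Lemma \ref{lem_weight} and induction along a composition series, the left-hand side then counts the factors \(I_Y\) with \(\dim Y=d-1\). Every component of \(X(y)\) gives such a factor. We have shown the following: if \(X\) is primitive and \(X(y)\) is reducible, then \(\cM\) has a factor \(I_W\) with \(\dim W=d-2\).

Now let \(\pi\colon B'\to B\) be any isogeny, possibly the identity. Put \(G'=G\times_BB'\), and lift \(u\) to \(u'\in G'\), with image \(b'\in B'\). This gives a degeneration with an isogeny \(A'_\KK\to A_\KK\) of degree \(\deg\pi\), and everything above applies to it. The preimage \(X'\) of \(X\) is irreducible and primitive. We may take \(\tilde\cX'=\tilde\cX\times_BB'\), and then \(X'(y)=\pi^{-1}X(y)\).

If this slice were reducible, then \(\cH_{d-1}(S'_y)\) would have a factor \(I_{W'}\) with \(\dim W'=d-2\). Put \(W=\pi(W')\). By invariance under \(\ker\pi\), there would be such a factor for every component of \(\pi^{-1}(W)\). No two of these components differ by a non-zero multiple of \(b'\). So Lemma \ref{lem_boundary}, \eqref{eq_orbits} and \eqref{eq_cover} would give
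\[
\deg\pi\cdot\chi(W)\le\chi(X')=\deg\pi\cdot\chi(X),
\]
contrary to the hypothesis.
\end{proof}

\subsection{Curves}

For curves, the induction works once we keep track of points in generic position.

\begin{prop}\label{prop_curves}
Let \((A;a_1,\dots,a_r)\) be generic, with \(g\ge3\). Suppose that a curve \(C\subset A\) contains \(m\ge1\) distinct points of the form \(y+a(\lambda)\), with \(y\) fixed. Then
\[
\chi(C)\ge(3/2)^{(g-3)/2}\sqrt m .
\]
\end{prop}

\begin{proof}
Translate so that \(y=0\). Degenerate with heights \(q\) for which the \(m\) numbers \(q(\lambda)\) are distinct modulo \(\ZZ\). Let \((D_1,x_1),\dots,(D_L,x_L)\) represent the vertices of \(C\).

Each point \(\bar a(\lambda)\) lies in \(C(q(\lambda))\), and so by Lemma \ref{lem_slices}(3) it lies on some vertex. For at least \(m-L\) values of \(\lambda\), there is no vertex of height \(q(\lambda)\). For these, \(\bar a(\lambda)\) defines an edge, and it lies on a vertex at each of the two ends. These edges are pairwise inequivalent. If \(g=3\), then Proposition \ref{prop_ineq} and Remark \ref{rmk_positive} give \(\chi(C)\ge L+(m-L)=m\), as required.

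Let \(g>3\). If \(\bar a(\lambda)\) lies on the vertex \((D_i+\mu b,x_i+\mu)\), then \(\bar a(\lambda)-\mu b\in D_i\). In this way we find \(m_i\) distinct points on \(D_i\), with \(\sum m_i\ge2m-L\). They are of the required form for the generic tuple \((B;\bar a_1,\dots,\bar a_r,b)\). If \(m_i=0\), we mark an arbitrary point and reset \(m_i=1\). By Proposition \ref{prop_ineq} and induction, it suffices to have \(\sum\sqrt{m_i}\ge\sqrt{3m/2}\).

If \(L\ge2\), then \((\sum\sqrt{m_i})^2\ge 2m-L+L(L-1)\ge2m\). If \(L=1\) and \(m\ge2\), then \(m_1\ge2m-1\ge3m/2\). If \(L=m=1\), then the two ends of any edge give two points of \(D_1\) which differ by a non-zero multiple of \(b\). We use these instead, so that \(m_1=2\).
\end{proof}

\subsection{Codimension Two}

For \(m\ge2\), let \(f(m)\) be the least value of \(\chi\) on a subvariety of codimension two in a generic abelian variety of dimension \(m\). Then \(f(2)=1\), and \(f\) is strictly increasing by Proposition \ref{prop_ineq} and Remark \ref{rmk_positive}.

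\begin{defn}
A \emph{configuration} of dimension \(m\) consists of
\begin{itemize}
\item a generic tuple \((A;a_1,\dots,a_r)\) with \(\dim A=m\);
\item a subvariety \(Y\subset A\) of codimension two;
\item a finite non-empty set \(\Lambda\subset\ZZ^r\), whose elements have first coordinate \(1\) and are distinct modulo \(3\);
\item for each \(\lambda\in\Lambda\), a primitive divisor \(E_\lambda\subset A\) containing both \(Y\) and \(Y+a(\lambda)\).
\end{itemize}
Its \emph{size} is \(|\Lambda|\) and its \emph{cost} is \(\max_\lambda\chi(E_\lambda)\).
\end{defn}

If \(f\) grows slowly, then configurations exist and their cost can be driven down. This is the content of the next two propositions.

\begin{prop}\label{prop_start}
Let \(n\ge14\) and suppose that \(f(n)<2f(n-12)\). Then there is a configuration of dimension \(n-12\) and size \(2^{11}\), with cost at most \(f(n)/2\) and with \(\chi(Y)\le f(n)\).
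\end{prop}

\begin{prop}\label{prop_block}
Suppose given a configuration of dimension \(m\ge9\), size \(M\ge2^{11}\) and cost \(c<f(m-7)\), with subvariety \(Y\). Then there is a configuration of dimension \(m-7\), with subvariety \(Y^*\), of one of two kinds:
\begin{itemize}
\item[(a)] size at least \(2M\), cost at most \(c/2\), and \(\chi(Y^*)\le\chi(Y)\);
\item[(b)] size at least \(M/10\), cost at most \(c\), and \(\chi(Y^*)\le\chi(Y)/2\).
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm_codim2}]
Suppose that \(n\) is minimal with \(f(n)<2^{(n-2)/190}\). Then \(n\ge3\), so \(f(n)\ge2\) and hence \(n>192\). By minimality,
\[
f(m)>2^{-(n-m)/190}f(n)\qquad(2\le m<n).
\]
In particular, Proposition \ref{prop_start} applies. Put \(m_j=n-12-7j\) for \(0\le j\le j_0=\lfloor(n-14)/7\rfloor\). Since \(12+7j\le19j\) for \(j\ge1\), we have
\begin{equation}\label{eq_slow}
f(m_j)>2^{-j/10}f(n)\qquad(1\le j\le j_0).
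\end{equation}

Suppose that we have applied Proposition \ref{prop_block} \(j\) times, and that outcome (b) occurred \(\beta\) times. The current subvariety shows that \(f(m_j)\le2^{-\beta}f(n)\), so \(\beta\le j/10\). The size is therefore at least \(2^{11}2^{j-\beta}10^{-\beta}\ge2^{11}\). The cost is at most
\[
2^{-1-9j/10}f(n)\le2^{-(j+1)/10}f(n).
\]
If \(j<j_0\), this is less than \(f(m_{j+1})\) by \eqref{eq_slow}, and we can apply the proposition again.

We thus reach \(j=j_0\ge(n-20)/7\). The cost is at least \(1\) by Remark \ref{rmk_positive}. Hence
\[
f(n)\ge2^{9(n-20)/70}>2^{(n-2)/190},
\]
a contradiction.
\end{proof}

Both propositions are proved by repeating one operation, which we call a \emph{step}. Take a configuration of dimension \(m\ge3\) and cost less than \(f(m-1)\), and degenerate it with heights \(q\in\frac13\ZZ^r\). By Proposition \ref{prop_lef}, the regular slices of each \(E_\lambda\) are primitive divisors in \(B\). By Proposition \ref{prop_ineq}, they have \(\chi\le\chi(E_\lambda)\).

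Next choose an edge \((Y',J)\) of \(Y\) as follows. If some edge has length greater than \(2/3\), we take it and call the step \emph{long}. Then \(\chi(Y')\le\chi(Y)\). Otherwise we call the step \emph{short}. The edges cover all regular heights, so in this case there are two inequivalent ones, and we take one with \(\chi(Y')\le\chi(Y)/2\). By \eqref{eq_shift}, whenever \(Y+a(\lambda)\subset E\) we have
\begin{equation}\label{eq_incidence}
Y'+\bar a(\lambda)+\mu b\subset E(x)\qquad\text{for regular }x\in J+q(\lambda)+\mu .
\end{equation}

The new tuple is \((B;\bar a_1,\dots,\bar a_r,b)\), and the new subvariety is \(Y'\). If \(J\) meets \(J+q(\lambda)+\mu\), then a regular slice of \(E_\lambda\) in the intersection is a divisor for the vector \((\lambda,\mu)\). We call this vector, with its divisor, a \emph{descendant} of \(\lambda\). We obtain two rules.
\begin{itemize}
\item[(R1)] If \(q(\lambda)\in\ZZ\), then \(\lambda\) has the descendant \((\lambda,-q(\lambda))\).
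\item[(R2)] If \(q(\lambda)\notin\ZZ\) and the step is long, then \(\lambda\) has the two descendants \((\lambda,\mu)\) and \((\lambda,\mu-1)\), where \(0<q(\lambda)+\mu<1\).
\end{itemize}
The vectors produced by these rules are again distinct modulo \(3\). The reduction in cost comes from the following lemma.

\begin{lem}\label{lem_halve}
Take a configuration of dimension \(m\ge4\) and cost less than \(f(m-2)\). Perform two steps, with heights \(q\) and then \(q'=(q,-\frac13)\), and suppose that both are long. If \(q(\lambda)\in\frac13+3\ZZ\), then after these steps there is a primitive divisor for some vector \((\lambda,*,*)\) which has \(\chi\le\chi(E_\lambda)/2\).
\end{lem}

\begin{proof}
We begin with two remarks on a divisor whose regular slices are irreducible. Its edges have disjoint intervals, which therefore have length at most \(1\). Also, by Lemma \ref{lem_slices}(4), it has no vertex at a height interior to an edge. By Lemma \ref{lem_slices}(3), its slice at any such height, regular or not, is the subvariety of that edge.

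Write \(E=E_\lambda\) and \(J=(\sigma,\sigma+\ell)\). Let \(\mu\in3\ZZ\) satisfy \(q(\lambda)+\mu=\frac13\), and put \(\lambda'=(\lambda,\mu)\) and \(e=(0,\dots,0,1)\). Modulo \(\ZZ\) we have \(q'(\lambda')\equiv\frac13\) and \(q'(e)\equiv-\frac13\). Choose regular heights
\[
x_1\in(\sigma+\tfrac13,\sigma+\tfrac23),\qquad x_2\in(\sigma,\sigma+\tfrac13)\cap(J-\tfrac23).
\]
By \eqref{eq_incidence}, \(E(x_1)\) is a divisor for \(\lambda'\), and \(E(x_2)\) is a divisor for \(\lambda'-e\). If the edges of \(E\) through \(x_1\) and \(x_2\) are inequivalent, then one of them has \(\chi\le\chi(E)/2\). Rule (R1) or (R2) for the second step then finishes the proof.

So suppose that they are equivalent. Then \(x_1\) and \(x_2+\nu\) lie in one edge for some integer \(\nu\). Since \(0<x_1-x_2<1\), we have \(\nu\in\{0,1\}\). The divisor \(E'=E(x_1)=E(x_2)+\nu b\) now contains three translates of \(Y'\). They are indexed by \(0,\lambda',\lambda'-e\) if \(\nu=0\), and by \(\lambda',0,e\) if \(\nu=1\). Translate \(E'\) so that the first index in the list becomes \(\kappa_0=0\). The other two become vectors \(\kappa_1,\kappa_2\) of the form \(\pm(\lambda,*)\), which we can number so that \(q'(\kappa_i)\equiv i/3\) modulo \(\ZZ\).

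Let \((Y'',J')\) be the edge chosen in the second step, and let \(b'\) be the new point. Let \(\sigma'\) be the left endpoint of \(J'\), and let \((D,\sigma')\) be a vertex of \(Y'\). By \eqref{eq_shift} there are integers \(\mu_i\) with
\begin{equation}\label{eq_three}
D+\bar a(\kappa_i)+\mu_ib'\subset E'(\sigma'+i/3),\qquad i=0,1,2,
\end{equation}
where \(\bar a\) now denotes reduction in the second step.

We claim that two inequivalent edges of \(E'\) meet \(J'\). Suppose not. If no edge of \(E'\) ends inside \(J'\), then \(\sigma'+\frac13\) and \(\sigma'+\frac23\) are interior to one edge. If some edge ends inside \(J'\), then two adjacent edges are equivalent. In that case all edges are equivalent, and their endpoints form a single coset of \(\ZZ\). Either way, two of the three heights in \eqref{eq_three} are interior to equivalent edges.

At these two heights \eqref{eq_three} is an equality, since both sides are irreducible of dimension \(m-3\). So \(D\) is invariant under translation by \(\bar a(\kappa_i-\kappa_j)+\nu'b'\), for some \(i\ne j\) and some integer \(\nu'\). This point is non-torsion by genericity, while \(D\) has finite stabilizer. The claim follows.

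Thus there is a regular \(x\in J'\) with \(\chi(E'(x))\le\chi(E')/2\le\chi(E)/2\). The second step is long, so the sets \(J'+\frac13+\ZZ\) and \(J'+\frac23+\ZZ\) cover \(\RR\). By \eqref{eq_incidence}, the divisor \(E'(x)\) contains \(Y''\) and its translate by some vector \(\pm(\lambda,*,*)\). If the sign is negative, we translate \(E'(x)\) to make it positive.
\end{proof}

We now prove the two propositions, starting with the second.

\begin{proof}[Proof of Proposition \ref{prop_block}]
Choose \(\varphi\in\{0,\dots,8\}^r\) uniformly at random. Any two elements of \(\Lambda\) are linearly independent modulo \(3\). So the residues of the numbers \(\varphi(\lambda)\) modulo \(9\) are uniform and pairwise independent. Put
\[
\Lambda_i=\{\lambda\in\Lambda:\varphi(\lambda)\equiv i \bmod 9\}.
\]
Then \(|\Lambda_i|\) has mean \(M/9\) and variance \(8M/81\). By Chebyshev's inequality, the event \(|\Lambda_i|<M/10\) has probability at most \(800/M<\frac12\). We can therefore fix \(\varphi\) such that both \(\Lambda_0\) and \(\Lambda_1\) have at least \(M/10\) elements.

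Perform seven steps. Use the heights \(\varphi/3\) in the first, \((\varphi/3,-\frac13)\) in the second, and \((\varphi/3,0,\dots,0)\) in the remaining five. The steps are allowed, because the cost never increases and \(f\) is increasing.

If \(\lambda\in\Lambda_0\), then the descendant given by (R1) in the first step has last coordinate divisible by \(3\). Hence (R1) applies in all seven steps. If some step is short, the descendants of \(\Lambda_0\) give outcome (b).

If every step is long, apply Lemma \ref{lem_halve} to each \(\lambda\in\Lambda_1\). Then apply (R2) in each of the last five steps. This gives size at least \(32M/10\) and cost at most \(c/2\), which is outcome (a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_start}]
Let \(X\) have codimension two in a generic abelian variety of dimension \(n\), with \(\chi(X)=f(n)\), and degenerate it. Since \(f(n)<2f(n-1)\), Proposition \ref{prop_ineq} shows that all edges of \(X\) are equivalent. So every component of a regular slice has the form \(Y_0+\mu b\), for one fixed \(Y_0\). The same proposition shows that a vertex \((D,x)\) has
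\[
\chi(D)\le f(n)-f(n-1)<f(n)/2 .
\]
Take \(X_v\) and \(Z_\pm\) as in Lemma \ref{lem_slices}(4). Then \(p(Z_\pm)=Y_0+\mu_\pm b\) with \(\mu_+\ne\mu_-\).

Choose an isogeny \(\pi\colon B'\to B\) and a primitive divisor \(E\subset B'\) mapping birationally onto \(D\). The rational map \(X_v\dashrightarrow E\) is a morphism, since \(X_v\) is smooth and \(B'\) is an abelian variety. Let \(Y_\pm\subset E\) be the images of \(Z_\pm\). They are components of \(\pi^{-1}(Y_0+\mu_\pm b)\). Hence \(Y_+=Y_-+a_1\), for some \(a_1\) with \(\pi(a_1)=(\mu_+-\mu_-)b\), and \((B';a_1)\) is generic. By \eqref{eq_mono} and Proposition \ref{prop_ineq}(2),
\[
\chi(Y_-)\le\chi(Z_-)\le f(n).
\]
So \(Y_-\) and \(E\) form a configuration of dimension \(n-1\), with \(\Lambda=\{1\}\) and cost at most \(f(n)/2<f(n-12)\).

Perform eleven steps with heights \((\frac13,0,\dots,0)\). A short step would give \(f(n-12)\le f(n)/2\), so all of them are long. By (R2), each one doubles the size.
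\end{proof}

It remains to assemble the two cases.

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let \(X\) have dimension \(d\ge1\) and codimension \(k\ge2\). By Proposition \ref{prop_ineq}, replacing \(X\) by a vertex or by an edge does not increase \(\chi\). Passing to a vertex \(k-2\) times gives a subvariety of codimension two in dimension \(d+2\). Passing to an edge \(d-1\) times gives a curve in dimension \(k+1\). By Theorem \ref{thm_codim2} and Proposition \ref{prop_curves},
\[
\log_2\chi(X)\ge\max\Big(\frac d{190},\frac{k-2}4\Big)\ge\frac{d+k-2}{194}\ge\frac{g-2}{200}.
\]
The upper bound is the case \(k=2\) of Proposition \ref{prop_ci} below.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_cdf}]
Let \(X\) be the Albanese image. By generic vanishing and semicontinuity, \(h^{d,0}(V)\ge h^0(\tilde X,\omega_{\tilde X})\ge\chi(X)\). If \(d=\dim V\), then \(\chi(V)\ge\chi(X)\) by \eqref{eq_mono}.
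\end{proof}

\section{Some specific computations}

Complete intersections show that exponential growth cannot be improved in any fixed codimension.

\begin{prop}\label{prop_ci}
For \(1\le k\le g-1\), a very general abelian variety of dimension \(g\) contains a subvariety \(X\) of codimension \(k\) with
\[
\chi(X)\le\sum_{j=0}^k(-1)^{k-j}\binom kj j^g\le k^g .
\]
\end{prop}

\begin{proof}
By \eqref{eq_mono}, taking the image under an isogeny does not increase \(\chi\). So we may assume that the polarization is principal. The theta divisor is then smooth, and the intersection \(X_k\) of \(k\) general translates is smooth and connected. The Koszul complex gives \(\chi(\cO_{X_k})=\sum_j(-1)^j\binom kj(-j)^g\). By Serre duality, \(\chi(X_k)\) is the displayed sum. This sum counts surjections from a set of size \(g\) to a set of size \(k\), so it is at most \(k^g\).
\end{proof}

\begin{cor}
For fixed \(k\ge2\), the least value of \(\chi\) on a subvariety of codimension \(k\) in a very general abelian variety of dimension \(g\) is \(2^{\Theta(g)}\).
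\end{cor}

In a Jacobian, the locus \(W_d\) is birational to a symmetric power of the curve, and \(\chi(W_d)=\binom{g-1}d\). The table compares the two kinds of example.

\begin{center}
\begin{tabular}{c||c|c|c}
\(g\) & \(\chi(W_1)=\chi(W_{g-2})\) & \(\chi(X_2)\) & \(\chi(X_{g-1})\)\\
\hline
3 & 2 & 6 & 6\\
4 & 3 & 14 & 36\\
5 & 4 & 30 & 240\\
6 & 5 & 62 & 1800\\
7 & 6 & 126 & 15120\\
8 & 7 & 254 & 141120
\end{tabular}
\end{center}

\medskip

Our argument does not apply to Jacobians because Lemma \ref{lem_degen} fails for them. When a curve acquires a node, the new point \(b\) is a difference of two points of the normalization. It is therefore far from generic, and its heights on all later circles cannot be prescribed.

\section{Conclusion and further work}

Theorem \ref{thm_main} limits what an extension of \cite{HR} to high dimension can count. On a very general abelian variety, the only positive-dimensional proper subvarieties with \(\chi<2^{(g-2)/200}\) are divisors. One may ask whether each of these is the image under an isogeny of a member of a linear system \(|L|\) with \(h^0(L)=\chi\), perhaps after lowering the exponent. If so, their enumeration would again reduce to a count of lattices. We have not proved this.

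We have not optimized the constants, and they are useful only for large \(g\). In codimension two, it is natural to ask whether the least value of \(\chi\) is \(2^{g+O(1)}\).

For curves we have not determined the order of growth. The lower bound of Proposition \ref{prop_curves} is exponential, while the upper bound of Proposition \ref{prop_ci} is factorial. Our method also gives no bound for gonality.

\end{document}
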